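\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,hyperref}
\allowdisplaybreaks
\hypersetup{hidelinks}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Es}{\mathsf{E}}
\newcommand{\Xs}{\mathsf{X}}
\newcommand{\ws}{\mathsf{w}}
\newcommand{\ys}{\mathsf{y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
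\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}{Problem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title[Uniform projection in higher dimensions]{Singular invariant measures with uniform projection in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katok--Knieper--Weiss conjectured that an invariant probability measure of a negatively curved geodesic flow which projects to the Riemannian volume must be the Liouville measure. Han recently proved this for surfaces. We show that the conjecture is false in every dimension $n\ge3$. Every hyperbolic metric on a closed $n$-manifold, and more generally every sufficiently pinched metric, is a $C^\infty$ limit of conformal metrics which have uncountably many singular ergodic measures with uniform projection. For the same metrics, every smooth probability density close to $1$ is the projection of an ergodic measure. The measures are Riesz products along the flow, and the metrics are random.
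\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
Consider a closed connected Riemannian manifold $\M$ of dimension $n$, with geodesic flow $a_t$ on the unit tangent bundle $\Pi:S\M\to\M$. The volume $d\Vol_\M$ and the Liouville measure $d\Vol_L$ are normalized to have mass one. Following Han \cite{Han}, a probability measure $\mu$ on $S\M$ is said to have uniform projection when $\Pi_*\mu=d\Vol_\M$.

\begin{prob}[Katok--Knieper--Weiss]\label{prob:KKW}
Assume that $\M$ has negative sectional curvature. Decide whether $d\Vol_L$ is the only $a_t$-invariant probability measure with uniform projection.
\end{prob}

Katok--Knieper--Weiss \cite[Conjecture 3]{KKW} predicted a positive answer. Han \cite[Theorem 1.1]{Han} confirmed it for $n=2$, even with ergodicity in place of negative curvature, by using holomorphic functions on the transport twistor space. For $n\ge3$, he showed that almost every ergodic component of such a measure has entropy at least $(n-1)/2$ if the curvature is at most $-1$, and he left the problem open. He also gave counterexamples to an analogous statement for hyperbolic toral automorphisms, by means of Riesz products.

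The question whether an invariant measure is determined by its projection was studied on spheres by Flaminio \cite{F} and Sutton \cite{Su}. The dimension of the projection on surfaces was studied by Ledrappier--Lindenstrauss \cite{LL}. If positivity is dropped, then there is no rigidity: Paternain--Salo--Uhlmann \cite{PSU} and Guillarmou \cite{G} constructed invariant \emph{distributions} with any prescribed smooth projection. Han's theorem shows that positivity is a real obstruction on surfaces. Our first main theorem shows that it need not be one in any higher dimension.

\begin{thm}[Singular measures with uniform projection]\label{thm:main}
Let $(\M,g_0)$ be a closed connected Riemannian manifold of dimension $n\ge3$ whose sectional curvature lies in $(-1-10^{-5},-1)$. Then every $C^\infty$ neighborhood of $g_0$ contains a smooth metric $g=e^{2\sigma}g_0$ whose geodesic flow has uncountably many ergodic probability measures $\mu$ with
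\[\Pi_*\mu=d\Vol_\M\quad\text{and}\quad\mu\perp d\Vol_L.\]
\end{thm}

After rescaling, $g_0$ can be any closed hyperbolic metric, and these exist in all dimensions. Together with Han's theorem, this settles the conjecture of \cite{KKW}: \emph{it holds in dimension $n$ if and only if $n=2$}. It also answers \cite[Problem 1]{Han} in the negative for each $n\ge3$.

Our second main theorem says that the projection can be prescribed, together with one further integral. Call a function $\vp$ on $S\M$ odd if $\vp(x,-v)=-\vp(x,v)$.

\begin{thm}[Ergodic measures with prescribed projection]\label{thm:prescribed}
The metric $g$ in Theorem \ref{thm:main} can be chosen with the following property. Let $\vp\in C^\infty(S\M)$ be real and odd, with non-zero integral over some closed orbit. Then there is $\ve_0>0$ such that, for every smooth probability density $\omega$ on $\M$ and every $s\in\R$ with $\|\omega-1\|_{C^2}+|s|\le\ve_0$, some ergodic invariant probability measure $\mu$ satisfies
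\[\Pi_*\mu=\omega\,d\Vol_\M\quad\text{and}\quad\int_{S\M}\vp\,d\mu=s.\]
\end{thm}

Such a function $\vp$ exists, because a closed orbit is disjoint from its reverse. Taking $\omega=1$ and $s\ne0$ gives distinct ergodic measures other than $d\Vol_L$. Distinct ergodic measures are mutually singular, so Theorem \ref{thm:prescribed} contains Theorem \ref{thm:main}.

\begin{rmk}[Outline of the proof]
We multiply the Liouville measure by factors $1+b\circ a_t$ at well separated random times $t$. The use of a Riesz product comes from \cite[Appendix A]{Han}. There, the unwanted frequencies are avoided. Here, the interactions between the factors produce errors in the projection at all frequencies, and we cancel these errors by inserting further, rarer factors. The new factors are obtained by inverting the normal operator of Guillarmou \cite{G}. They are positive if the error at frequency $\lambda$, after one derivative, has integral $O(\lambda^{-c})$ along \emph{every} short geodesic $\gamma$.

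We prove this bound for a random conformal factor, by estimating a high moment. The moment is an integral over $k$-tuples of geodesics which cross $\gamma$. If one of them has a piece which no other piece follows, then a random bump placed there makes the contribution of the tuple negligible. So every piece must be traveled twice. This is improbable, but only enough to reach the borderline exponent $c=0$. The gain comes from the fact that crossing $\gamma$ is a condition of codimension $n-2$, which is no condition on a surface.
\end{rmk}

Averaging over parameters to obtain regular projections is the transversality method; see Peres--Schlag \cite{PS}. The idea that small random bumps give independent phases to different long trajectories appears in the work of Ingremeau--Vogel \cite{IV1,IV2} on Lagrangian states and eigenfunctions. Random local perturbations of the metric are used by Drach--Kaloshin \cite{DK} to separate the lengths of closed geodesics. In our problem, the recurrent trajectories cannot be discarded, and much of the proof consists in counting them.

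\begin{rmk}
The metric $g$ is random. We do not decide Problem \ref{prob:KKW} for a hyperbolic metric itself, nor do we remove the pinching. The constant $10^{-5}$ is not optimized.
\end{rmk}

\subsection{Equidistribution of eigenfunctions}
On a negatively curved surface, equidistribution of eigenfunctions in the physical space implies equidistribution in the phase space \cite[Theorem 1.4]{Han}. The only property of semiclassical measures used there is invariance. By Theorem \ref{thm:main}, a proof of this implication for all negatively curved manifolds of a dimension $n\ge3$ must use more. We do not claim that our measures are semiclassical measures.

\subsection*{Organization of the paper}
In Section \ref{sec:random}, we define the random metric, state the moment estimate, and prove the cancellation. Section \ref{sec:recurrence} counts the remaining tuples and completes the moment estimate. Section \ref{sec:riesz} constructs the measures and proves Theorem \ref{thm:prescribed}.

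%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Random metrics}\label{sec:random}
Let $g_0$ be as in Theorem \ref{thm:main}. For a positive integer $T$, write
\[m=n-1,\quad\ve=10^{-5},\quad\eta=10^{-4},\quad\lambda=e^T,\quad\Lambda=\lambda^{\eta/2},\quad L=\lceil T^{1/4}\rceil,\quad\rho=e^{-L}.\]
Asymptotic notation refers to $T\to\infty$. Fix a small $\delta>0$ depending on $g_0$, much smaller than the injectivity radius. Fix a smooth even function $\chi\ge0$ supported in $[-\delta^2,\delta^2]$ with integral $1$. The unit tangent bundles of conformal metrics are identified by rescaling.

\subsection{The conformal factor}
Let $\chi_0\ge0$ be a smooth radial function supported in the unit ball of $\R^n$ with $\chi_0(0)>0$. Let $r_i=e^{-\sqrt i}$, and let $X_i$ be a maximal $r_i^6$-separated subset of $\M$. For $x\in X_i$, $R\in\{r_i,r_i^3\}$, and a multi-index $|\alpha|\le2$, define the bump
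\[\psi_{x,R,\alpha}(w)=\chi_0(w/R)\,(w/R)^\alpha,\]
where $w$ denotes $g_0$-normal coordinates at $x$. Put
\[W_i=e^{-i}\sum_{x,R,\alpha}\tau_{i,x,R,\alpha}\psi_{x,R,\alpha},\qquad\sigma=\sum_{i\ge i_0}W_i,\qquad g=e^{2\sigma}g_0.\]
The coefficients are independent and have a common smooth density supported in $[-1,1]$. We have $\|W_i\|_{C^j}\le C_je^{-i+C_j\sqrt i}$. Take $i_0$ large. Then, for all values of the coefficients in $[-1,1]$, the metric $g$ is as close to $g_0$ in $C^\infty$ as we wish, and its curvature lies in $[-(1+\ve)^2,-1]$. The constants in Sections \ref{sec:segments}--\ref{sec:momentproof} are uniform over these metrics.

\subsection{The moment estimate}
A $g_0$-orthonormal frame gives $g_0$-normal coordinates $x=(x_1,x')\in\R\times\R^m$. Denote by $\gamma$ the short $g$-geodesic from $(-\delta,0)$ to $(\delta,0)$. It is a graph $x'=Y(x_1)$. Write $\ys(x)=x'-Y(x_1)$. Our test functions are
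\begin{equation}\label{eq:K}
K(x)=\lambda^n\int_{\R^m}e^{i\lambda\zeta\cdot\ys(x)}\beta(x,\zeta)\,d\zeta,
\end{equation}
where $\beta$ is smooth and supported in $\{|x|\le\delta/2,\ 1/10\le|\zeta|\le10\}$. Thus $K$ models the part at frequency $\lambda$ of one derivative of the arc length measure on $\gamma$. For smooth functions $b_i$ on $S\M$ and times $t_i$, let
\[F=\prod_{i=1}^qb_i\circ a_{t_i}\quad\text{and}\quad I=\int_{S\M}F\cdot(K\circ\Pi)\,dz,\]
where $dz$ is the Liouville measure of $g$ before normalization.

\begin{prop}[Moments]\label{prop:moment}
Fix an even integer $k\ge2$ and an integer $B\ge1$. Suppose that the frame, $\beta$, $b_i$, and $t_i$ are not random, that the $t_i$ are distinct integers in $[-BT,BT]$, and that
\[|b_i|\le1\quad\text{and}\quad\|b_i\|_{C^j}+\|\beta\|_{C^j}\le C_j\Lambda^j\quad\text{for all }j.\]
Then $\Eb|I|^k\le C\lambda^{-k/1000}$, where $C$ is independent of $T$ and uniform over such data.
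\end{prop}

The proof ends in Section \ref{sec:momentproof}. We first deduce a statement in which the data may depend on the metric. It is the only property of $g$ used in Section \ref{sec:riesz}. Write $c_*=1/2000$.

\begin{prop}[Almost sure cancellation]\label{prop:as}
There is an integer $r$ such that almost every $g$ admits constants $C_0\ge1$ and $C_B$, $B=1,2,\dots$, with
\begin{equation}\label{eq:as}
|I|\le C_B\lambda^{-c_*}\|\beta\|_{C^r}\prod_{i=1}^q\left(C_0\|b_i\|_{C^r}\right).
\end{equation}
This holds for all $T$, all frames, all $\beta$ supported in $\{|x|\le\delta/3,\ 1/5\le|\zeta|\le5\}$, all $q$, all smooth $b_i$, and all real $t_i\in[-BT,BT]$.
\end{prop}

\begin{proof}
Let $e_1,e_2,\dots$ be an orthogonal basis of Laplacian eigenfunctions on the unit tangent bundle of $g_0$, ordered by eigenvalue and normalized in $L^\infty$. Let $\beta_1,\beta_2,\dots$ be the Fourier exponentials of a large box in $(x,\zeta)$, ordered by frequency and multiplied by a fixed cutoff. The cutoff is supported as in \eqref{eq:K} and equals $1$ on the smaller set in the statement. Then $\|e_\nu\|_{C^j}+\|\beta_\nu\|_{C^j}\le C_j\nu^j$.

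Fix a frame and a set of distinct integer times. Take $\beta=\beta_{\nu_0}$ and $b_i=e_{\nu_i}$. If all $\nu_i\le\Lambda$, use Proposition \ref{prop:moment}. Otherwise, use $|I|\le C\lambda^n$. With $N_0=2(n+1)/\eta$, both cases give
\[(\Eb|I|^k)^{1/k}\le C\lambda^{-2c_*}\prod_{i=0}^q\nu_i^{N_0}.\]
Since $\sum_\nu\nu^{-2}<2$, the random variable
\[\mathcal Z=\sum_{\nu_0,\dots,\nu_q}|I|\prod_{i=0}^q\tfrac12\nu_i^{-N_0-2}\]
has $L^k$ norm at most $C\lambda^{-2c_*}$. So $\mathcal Z>\lambda^{-c_*}$ with probability at most $C\lambda^{-c_*k}$.

There are $2^{2BT+1}$ sets of times, and a $\lambda^{-n-2}$-net of frames has $\lambda^{O(1)}$ elements. Take $k$ large in terms of $B$. By the Borel--Cantelli lemma, almost surely $\mathcal Z\le\lambda^{-c_*}$ for all these choices once $T$ is large. For $r$ large in terms of $N_0$, the $\nu$-th coefficient of a smooth $b$ is at most $C\nu^{-N_0-2}\|b\|_{C^r}$, and likewise for $\beta$. By multilinearity, \eqref{eq:as} follows for integer times and frames in the net.

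As a function of the frame, $I$ has Lipschitz constant at most $C\lambda^{n+1}\|\beta\|_{C^1}\prod\|b_i\|_\infty$. This gives all frames. For real times, absorb the fractional part of $t_i$ into $b_i$ and multiply together the factors with the same integer time. This only changes $C_0$, independently of $B$.
\end{proof}

\subsection{Geodesic segments with fixed endpoints}\label{sec:segments}
An orbit with a fixed initial vector depends very sensitively on the metric, but a segment with fixed endpoints does not. So we rewrite $I$ in terms of endpoints.

Let $H=(B+2)T$. For $p=(p_-,p_+)\in(\widetilde\M\times\widetilde\M)/\pi_1(\M)$, denote by $\gamma_p$ the unit speed $g$-geodesic through $p_-$ and $p_+$, with the midpoint at time $0$. Denote by $\ell(p)$ the distance between the endpoints and by $\Theta(p)$ the density of the volume in polar coordinates about $p_-$, evaluated at $p_+$. The product of the two $g$-volumes is $\Theta\,d\ell\,dz$, where $z=\dot\gamma_p(0)$. Writing $dp$ for the product of the $g_0$-volumes and using the invariance of $dz$, we obtain
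\begin{equation}\label{eq:endpoints}
I=\int\Jc(p)\,dp,\qquad\Jc(p)=\ws(p)\int\chi(t)F(\dot\gamma_p(t))K(\gamma_p(t))\,dt,
\end{equation}
where $\ws=\chi(\ell-2H)\Theta^{-1}e^{n\sigma(p_-)+n\sigma(p_+)}$. The image of $\ws\,dp$ under $p\mapsto\dot\gamma_p(0)$ is $dz$. Define $\widetilde\ws$ like $\ws$, with $\chi$ replaced by the indicator function of $[-1,1]$. Then $\int\widetilde\ws\,dp\le C$.

Along a segment, let $G(u,u')$ be the Dirichlet Green function of the normal Jacobi operator $y\mapsto y''+\mathrm{Rm}(u)y$. For a normal vector $\zeta$, the field $J=G(\cdot,u')\zeta$ is a Jacobi field on each side of $u'$ and vanishes at the endpoints. The Rauch comparison theorem gives $\|G(u,u')\|\le Ce^{-|u-u'|}$. If the segment is $[-H',H']$ with $|H'-H|\le1$, and $|u'|\le1$, it also gives
\begin{equation}\label{eq:green}
|J(u)|\ge c|\zeta|e^{-(1+\ve)|u|}\text{ for }|u|\le T,\qquad|J'(u)|\le C|J(u)|\text{ for }|u|\le H'-\delta^2.
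\end{equation}

\begin{lemma}[Motion of a segment]\label{lemma:motion}
Let $g'$ be one of our metrics, and let $g_\tau=\exp(2\sum_\alpha\tau_\alpha\psi_\alpha)g'$, where the sum has a bounded number of terms and $|\tau_\alpha|\le1$. Suppose that $\|\psi_\alpha\|_{C^j}\le A\lambda^{o(1)}$ for each $j$, with $A\le C\lambda^{-\eta}$. Take a $g'$-geodesic segment of length between $\delta$ and $3H$, with Fermi coordinates $(u,y)$. Let $U$ be the set of times at which it meets the supports of the $\psi_\alpha$. Then the $g_\tau$-geodesic with the same endpoints in $\widetilde\M$ is a graph $y(\tau,u)$, and the following hold for $j\ge1$.
\begin{enumerate}[(i)]
\item $|\partial_\tau^jy|+|\partial_\tau^j\partial_uy|\le A^j\lambda^{o(1)}e^{-\dist(u,U)}$. In particular, $y=0$ if $U$ is empty.
\item $\partial_{\tau_\alpha}y(0,u)=\int G(u,u')\nabla^\perp\psi_\alpha(u',0)\,du'$.
\item The $j$-th $\tau$-derivatives of the arc length parameter, of $\ell$, and of $\log\Theta$ are $O(A^j\lambda^{o(1)})$.
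\end{enumerate}
\end{lemma}

\begin{proof}
The geodesic equation for a graph has the form $y''=\mathcal F(u,y,y',A\tau)$. The derivatives of $\mathcal F$ are $\lambda^{o(1)}$, and $\mathcal F(u,0,0,\cdot)=0$ for $u\notin U$. The linearization at $y=0$, $\tau=0$ is
\[y''+\mathrm{Rm}(u)y=\sum_\alpha\tau_\alpha\nabla^\perp\psi_\alpha.\]
Use the $C^2$ and $C^0$ norms with weight $e^{\dist(u,U)}$. By the bound on $G$, the inverse of the Jacobi operator has norm $O(H)$ between these spaces. The nonlinear equation defines a smooth map between them, with derivatives $\lambda^{o(1)}$. Since $A\lambda^{o(1)}\to0$, the implicit function theorem gives (i) and (ii). The solution is the required geodesic, because geodesics with given endpoints in $\widetilde\M$ are unique.

The claims on lengths follow by integration. The logarithmic derivative of the polar density along the segment is the trace of the solution $\mathsf U\ge1$ of $\mathsf U'+\mathsf U^2+\mathrm{Rm}=0$. In a parallel frame, each $\tau$-derivative $V$ of $\mathsf U$ solves an equation with left-hand side $V'+\mathsf UV+V\mathsf U$. The right-hand side involves the curvature and lower derivatives. The homogeneous equation is contracting, so each differentiation costs only a factor $A\lambda^{o(1)}$. This proves (iii).
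\end{proof}

\subsection{Cancellation from one bump}\label{sec:cancel}
Since $\overline K$ also has the form \eqref{eq:K}, the quantity $|I|^k$ is an integral of $k$ factors of the form $\Jc(p_l)$. We suppress the conjugations. Write $\gamma_l=\gamma_{p_l}$. Extend these segments and $\gamma$ to complete geodesics, with the midpoint of $\gamma$ at time $0$.

A \emph{position} is a pair $x=(l,t)$ with $1\le l\le k$, and we write $z_x=\dot\gamma_l(t)$. Distances between unit vectors are taken up to sign:
\[d(z,z')=\min_\pm\dist(z,\pm z').\]
Two positions $(l,t)$ and $(l',t')$ are \emph{apart} if $l\ne l'$ or $|t-t'|\ge\delta$. Two positions $x,x'$ are \emph{$\varrho$-neighbors} if they are apart and $d(z_x,z_{x'})\le\varrho$. If $\varrho$ is small, the times of two $\varrho$-neighbors on the same geodesic differ by at least $10\delta$. Hence, when we slide two neighbors along their geodesics, they remain apart and keep their order as long as they stay close.

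For $\varsigma\in\{1,2\}$, consider the following conditions, in which the neighbors must have times in $[-H-2,H+2]$.
\begin{enumerate}
\item[$(\mathrm A_\varsigma)$] Each position with $2\le|t|\le(1-2\eta)T$ is within $\varsigma\rho$ of $\dot\gamma([-1,1])$ or has a $\varsigma\rho$-neighbor.
\item[$(\mathrm B_\varsigma)$] Each position with $2\le|t|\le T/10$ is within $\varsigma\rho$ of $\dot\gamma([-1,1])$, or has two $\varsigma\rho$-neighbors which are apart, or has a $\varsigma\lambda^{-1/4}$-neighbor.
\end{enumerate}
Let $i_1=\lfloor\eta T\rfloor$ and $i_2=\lfloor T/2\rfloor$. Obtain $g^{(1)}$ from $g$ by deleting $W_{i_1}$ and $W_{i_2}$, and obtain $g^{(2)}$ by deleting only $W_{i_2}$. For fixed $p_1,\dots,p_k$, let $\mathcal B$ be the event that $(\mathrm A_1)$ fails for $g^{(1)}$ or $(\mathrm B_1)$ fails for $g^{(2)}$. By Lemma \ref{lemma:motion},
\begin{equation}\label{eq:outside}
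\text{outside $\mathcal B$, either $\textstyle\prod_l\Jc(p_l)=0$ or $(\mathrm A_2)$ and $(\mathrm B_2)$ hold for $g$.}
\end{equation}

\begin{lemma}[Cancellation]\label{lemma:cancel}
Uniformly in $p_1,\dots,p_k$,
\[\Eb\Big(\mathbf 1_{\mathcal B}\prod_l\Jc(p_l)\Big)=O(\lambda^{-\infty})\,\Eb\prod_l\widetilde\ws(p_l).\]
\end{lemma}

\begin{proof}
In Case A, condition $(\mathrm A_1)$ fails for $g^{(1)}$. We put $i=i_1$ and condition on all fields except $W_{i_1},W_{i_2}$. In Case B, it holds, but $(\mathrm B_1)$ fails for $g^{(2)}$. We put $i=i_2$ and condition on all fields except $W_{i_2}$. Each case is determined by the conditioning. We may assume that the lengths of the segments are within $1/2$ of $2H$, since otherwise the product vanishes. Let $x=(l,t)$ be a position which violates the condition.

\textit{Step 1: Choice of the bump.} We work in $g^{(1)}$ or $g^{(2)}$, respectively. A \emph{strand} is a passage of one of the $k$ segments, or of the short segment $\gamma$, through the ball of radius $2\delta$ about $\gamma_l(t)$, prolonged across the ball if necessary. We exclude the passage containing $x$. There are $O(T)$ strands. For each one, let $\Delta$ be the distance from $z_x$ to its tangent vectors. In Case A, all strands have $\Delta>\rho$. In Case B, at most one has $\Delta\le\rho$, and it has $\Delta>\lambda^{-1/4}$.

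The separation $v$ of two close geodesics satisfies $|v''|\le C(|v|+|v'|)$ and $|v|+|v'|\asymp\Delta$. So the times $u\in[t-\delta,t+\delta]$ at which $\gamma_l(u)$ is within distance $D$ of a strand have measure $O(D/\Delta)$. The same bound is clear for a transversal strand.

If some strand has $\Delta\le r_i^2$, call it the \emph{companion} and put $R=r_i$. Otherwise, put $R=r_i^3$. There is no companion in Case A. Since $Tr_i/\rho\to0$, we can choose $u_0\in[t-\delta,t+\delta]$ such that:
\begin{itemize}
\item every strand except the companion is at distance at least $10R$ from $\gamma_l(u_0)$;
\item the companion is at distance at least $c\Delta$ from $\gamma_l(u_0)$, and the time of its closest point differs by at least $3\delta^2$ from the times of the midpoint and the endpoints of its segment.
\end{itemize}
If that closest point lies beyond the end of the segment, we disregard the companion.

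Take a point of $X_i$ within $O(R^2)$ of $\gamma_l(u_0)$. Let $\psi_\alpha$ be the bumps of radius $R$ at this point, and let $\tau=(\tau_\alpha)$ be their coefficients in $W_i$. Condition on all the other coefficients, and let $g'$ be the metric with $\tau=0$. By Lemma \ref{lemma:motion}, passing to $g'$ moves the segments by $e^{-i}\lambda^{o(1)}$. This is negligible compared with $R^2$ and with the $\Delta$ of the companion. So the above geometry persists. In particular, $\gamma$ and $\ys$ do not depend on $\tau$.

\textit{Step 2: The phase.} Parametrize the $l'$-th segment by the Fermi coordinate $u_{l'}$ of its $g'$-geodesic, and insert \eqref{eq:K}. Then
\[\prod_{l'}\Jc(p_{l'})=\lambda^{nk}\iint e^{i\lambda\Phi}\mathcal A\,du\,d\zeta,\qquad\Phi=\sum_{l'}\zeta_{l'}\cdot\ys\big(u_{l'},y_{l'}(\tau,u_{l'})\big),\]
where $|u_{l'}|\le2\delta^2$ on the support of $\mathcal A$. The function $F$ has $O(T)$ factors and $\Lambda e^{-i}\lambda^{o(1)}\le1$. So by Lemma \ref{lemma:motion}, all $\tau$-derivatives of $\mathcal A$ are $O(\prod\widetilde\ws)$. Each $u$-derivative costs a factor $O(T\Lambda)$.

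Consider the covector $d(\zeta_l\cdot\ys)$ along $\gamma_l$, whose length is comparable to $1$. If its tangential part at $u_l=0$ is at least half of its length, then integration by parts in $u_l$ gives the required bound. So assume that its normal part is bounded below for $|u_l|\le2\delta^2$. Fix $u$ and $\zeta$. By (ii) of Lemma \ref{lemma:motion},
\[\partial_{\tau_\alpha}\Phi\big|_{\tau=0}=e^{-i}\mathcal D(\psi_\alpha),\qquad\mathcal D(\psi)=\int d\psi(J_1)+\int d\psi(J_2).\]
The integrals are along $\gamma_l$ near $u_0$ and along the companion. The fields $J_1,J_2$ are normal Jacobi fields as in \eqref{eq:green}, and $J_2=0$ if there is no companion. Moreover, $|J_1(u_0)|\ge ce^{-(1+\ve)|t|}$.

\textit{Step 3: The two integrals cannot cancel.} Use Fermi coordinates $(u,y)$ along $\gamma_l$. The companion is a graph $y=v(u)$ with $|v|+|v'|\le C\Delta$ and $|v(u_0)|\ge c\Delta$. The $u$-component of $J_2$ is $O(\Delta|J_2|)$. Denote its $y$-component again by $J_2$, and put $S=J_1+J_2$. Then
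\[S''+\mathrm{Rm}(u)S=O(\Delta|J_2|).\]
Since $\Delta\le R^2$, Taylor's formula in $y$ gives, for a bounded combination $\psi$ of the $\psi_\alpha$,
\[\mathcal D(\psi)=\int\Big(S\cdot\nabla_y\psi(u,0)+\nabla_y^2\psi(u,0)(J_2,v)\Big)\,du+O(\Delta|J_2(u_0)|).\]
Put $\mathcal Q=|S(u_0)|+R|S'(u_0)|+R^{-1}\Delta|J_2(u_0)|$. In the variables $(\tilde u,\tilde y)=(u-u_0,y)/R$, for each polynomial $P$ of degree at most two, some such combination equals $\tilde\chi P+O(R)$ in $C^3$. Here $\tilde\chi$ is a fixed dilate of $\chi_0$, so it is radial. Take $P=\tilde y_\mu$, $P=\tilde u\tilde y_\mu$, and $P=\tilde y_\mu\tilde y_\nu$. Up to errors $O(R\mathcal Q)$, the values of $\mathcal D$ are
\[c_1S_\mu,\qquad c_2RS'_\mu,\qquad c_1R^{-1}\big((J_2)_\mu v_\nu+(J_2)_\nu v_\mu\big),\]
evaluated at $u_0$, with $c_1,c_2\asymp1$. The symmetrized product of two vectors has norm comparable to the product of their norms. Hence $\max_\alpha|\mathcal D(\psi_\alpha)|\ge c\mathcal Q$. Since $|J_1|\le|S|+|J_2|$, the number $\mathfrak s=|\nabla_\tau\Phi(0)|$ satisfies
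\[\mathfrak s\ge c\lambda^{-\eta}e^{-(1+\ve)|t|}\ \text{ in Case A},\qquad\mathfrak s\ge c\lambda^{-1/2-1/4-(1+\ve)/10}\ge\lambda^{-0.9}\ \text{ in Case B}.\]

\textit{Step 4: Integration by parts in $\tau$.} In Case A, only $\gamma_l$ meets the bump, and only near time $t$. By (i) of Lemma \ref{lemma:motion}, the $\tau$-derivatives of $\Phi$ of order at least two are $O(\lambda^{-2\eta+o(1)}e^{-|t|})=o(\mathfrak s)$. Also $\lambda\mathfrak s\ge c\lambda^{\eta-\ve}$, since $|t|\le(1-2\eta)T$. In Case B, these derivatives are $O(\lambda^{-1+o(1)})=o(\mathfrak s)$, and $\lambda\mathfrak s\ge\lambda^{0.1}$.

In both cases, $\Phi/\mathfrak s$ has bounded derivatives and its gradient is bounded below for all $\tau$. The density of $\tau$ is smooth and compactly supported. So each integration by parts gains a factor $(\lambda\mathfrak s)^{-1}$, and the lemma follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
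\section{Recurrent geodesics}\label{sec:recurrence}
In this section, the metric $g$ is fixed, and the vectors $\dot\gamma_1(0),\dots,\dot\gamma_k(0)$ are independent with law $d\Vol_L$. Only tuples which satisfy the following crossing condition will matter.
\begin{enumerate}
\item[$(\mathrm C)$] Each $\gamma_l([-1,1])$ comes within $\lambda^{-1/2}$ of $\gamma([-1,1])$.
\end{enumerate}
Order the positions with $|t|\le2H$ lexicographically, and write $|\cdot|$ for the Lebesgue measure on them. Let $C_1$ be a large constant. Define $O^-$ as the set of these positions which have an earlier $C_1\rho$-neighbor among them, or which lie within $C_1\rho$ of $\dot\gamma([-2H,2H])$. Define $O^+$ in the same way with later neighbors. Put
\[V=|O^-\cap O^+|,\qquad T_1=T/10,\qquad\phi_l=\max\big\{\lambda^{-1},\,d\big(\dot\gamma_l(0),\dot\gamma([-1,1])\big)\big\}.\]

\subsection{The probability of recurrence}
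The first lemma says that repeating an earlier piece costs $e^{-m}$ per unit time, and that crossing $\gamma$ has a separate cost.

\begin{lemma}[Cost of recurrence]\label{lemma:cost}
Let $S\subset\{1,\dots,k\}$ and $N\ge0$. The probability that $(\mathrm C)$ holds and $|O^-\setminus(S\times[0,T_1])|\ge N$ is at most
\[\exp\big(-mN-(m-1)T_1\#S+o(T)\big).\]
The same is true with $O^+\setminus(S\times[-T_1,0])$.
\end{lemma}

\begin{proof}
The second statement follows from the first by reversing the geodesics and their order.

\textit{Step 1: Discretization.} Remove $S\times[-L,T_1+1]$ from $O^-$. The rest has measure at least $N-O(L)$. By averaging, it has at least $N/L-O(1)$ points with times in some progression $u+L\Z$. Round $u$ down to an integer and slide the neighbors accordingly. Each resulting position $x$ satisfies a \emph{return condition}:
\[d(z_x,z)\le C\rho\quad\text{for some tangent vector $z$ of $I_x$}.\]
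Here $I_x$ is an arc of length $\delta$ from a fixed subdivision. It lies on $\gamma$, on an earlier geodesic, or on the same geodesic at least $\delta$ before $x$.

There are $T^{O(T/L)}=e^{o(T)}$ choices of the positions and arcs, so we fix them. Give each return condition the duration $L$. For $l\in S$, place the crossing condition for $\gamma_l$ at the position $(l,0)$ and give it the duration $T_1$. Each condition then ends before the next one begins. We bound the probability one geodesic at a time, with the earlier geodesics fixed.

\textit{Step 2: One condition.} Regard a condition at $x$ as a condition on $z_x$. Let $E$ be the set where it holds in a strong unstable disk $D$ of radius $\delta^2$. We use the horospherical distance $d^u$, which $a_{-t}$ contracts at least by the factor $e^{-t}$.

For a return condition, we claim that $E$ has diameter $O(\rho)$. Let $z,z'\in E$, and let $\mathfrak g$ be the geodesic arc of length $4\delta$ centered at $z$. Since $\mathfrak g$ is orthogonal to the horosphere,
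\[\dist(\Pi z',\mathfrak g)\ge(1-C\delta^2)\,d^u(z,z').\]
The arc $I_x$ for $z$ lies within $C\rho$ of $\mathfrak g$, and $\Pi z'$ lies within $C\rho$ of the arc $I_x$ for $z'$. If the two arcs do not coincide, they are in the past of $z$ and $z'$, so they are within $e^{-\delta}d^u(z,z')$ of each other. Hence
\[(1-C\delta^2)\,d^u(z,z')\le C\rho+e^{-\delta}d^u(z,z'),\]
which proves the claim for small $\delta$. So the $e^{-L}$-neighborhood of $E$ has measure at most $Ce^{-mL}$.

For a crossing condition, note that $(z,t)\mapsto\Pi a_tz$ is a local diffeomorphism on $D\times[-2,2]$ with uniform bounds. So $E$ lies within $C\lambda^{-1/2}$ of a bounded number of curves of bounded length. Its $e^{-T_1}$-neighborhood has measure at most $Ce^{-(m-1)T_1}$.

\textit{Step 3: Successive conditions.} Let $P_j$ be the supremum, over disks $D$ at the time of the $j$-th condition, of the measure of the set where this condition and all later ones on the same geodesic hold. Flow $E$ to the time of the next condition. Cover the image, with bounded overlap, by unstable disks of radius $\delta^2$ centered on it. Their preimages lie in the neighborhood of $E$ estimated in Step 2. On each of them, the unstable Jacobian has bounded distortion. Therefore
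\[P_j\le Ce^{-mL}P_{j+1}\quad\text{or}\quad P_j\le Ce^{-(m-1)T_1}P_{j+1},\]
according to the type of the condition. The conditional measures of $d\Vol_L$ on unstable disks have bounded densities, and $C^{O(T/L)}=e^{o(T)}$. Multiplying the bounds proves the lemma.
\end{proof}

\subsection{The structure of recurrent tuples}
Condition $(\mathrm A_2)$ makes $O^-$ or $O^+$ large. Condition $(\mathrm B_2)$ ensures that either they overlap substantially, or the cost of crossing can be added for many geodesics.

\begin{lemma}[Recurrent tuples]\label{lemma:structure}
Suppose that $(\mathrm A_2)$ and $(\mathrm B_2)$ hold.
\begin{enumerate}[(i)]
\item $|O^-|+|O^+|\ge2k(1-2\eta)T+V-O(1)$.
\item $\sum_l\log(1/\phi_l)\le(1+\ve)V/2+o(T)$.
\item For all but at most $17V/(2T_1-4)$ indices $l$, the set $\{l\}\times[-T_1,T_1]$ is contained in $O^+$ or contained in $O^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
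By $(\mathrm A_2)$, the union $O^-\cup O^+$ contains all positions with $2\le|t|\le(1-2\eta)T$. This is (i). Next, $\|da_t\|\le Ce^{(1+\ve)|t|}$. So the positions $(l,t)$ with $(1+\ve)|t|\le\log(1/\phi_l)-L-C$ lie within $\rho$ of $\dot\gamma([-2H,2H])$. They belong to $O^-\cap O^+$, which gives (ii).

Let $E$ be the set of positions with $|t|\le T_1$ which have two $2\rho$-neighbors, as in $(\mathrm B_2)$, that are apart. If $x\in E\setminus O^-$, both neighbors come after $x$. Let $y(x)$ be the earlier of the two. It has a $4\rho$-neighbor on each side. So the interval of length $\delta/2$ centered at $y(x)$ lies in $O^-\cap O^+$, provided that $C_1$ is large.

Let $x$ run through a maximal $2\delta$-separated subset of $E\setminus O^-$. The corresponding intervals are disjoint. Indeed, if those of $x'<x$ met, then $x$ would have a $C_1\rho$-neighbor within time $\delta/2$ of $x'$, and so $x\in O^-$. It follows that $|E\setminus O^-|\le8V$. By symmetry, $|E\setminus O^+|\le8V$. Hence the positions which satisfy one of the first two alternatives in $(\mathrm B_2)$ have measure at most $17V$.

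Thus, apart from at most $17V/(2T_1-4)$ indices $l$, some position $(l,t)$ with $|t|\le T_1$ has a $2\lambda^{-1/4}$-neighbor. Slide this pair until $t$ has covered $[-T_1,T_1]$. Their distance stays below $C\lambda^{-1/4}e^{2(1+\ve)T_1}\le\rho$. So they remain neighbors and keep their order. This proves (iii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:moment}}\label{sec:momentproof}
We have $|K|\le C\lambda^n$, and integration by parts in $\zeta$ gives $K=O(\lambda^{-\infty})$ where $|\ys|\ge\lambda^{\eta-1}$. During $|t|\le\delta^2$, the geodesic $\gamma_l$ spends time at most $C\lambda^{\eta-1}/\phi_l$ in the remaining tube. By \eqref{eq:endpoints}, \eqref{eq:outside}, and Lemma \ref{lemma:cancel},
\begin{equation}\label{eq:reduce}
\Eb|I|^k\le C\lambda^{(m+\eta)k}\sup_g\int_{(\mathrm A_2),(\mathrm B_2),(\mathrm C)}\prod_l\phi_l^{-1}\,d\Vol_L^{\otimes k}+O(\lambda^{-\infty}).
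\end{equation}
We claim that the integral is at most
\begin{equation}\label{eq:claim}
\exp\big(-mk(1-2\eta)T-(m-1)kT_1/50+o(T)\big).
\end{equation}
We may fix the integer parts of the measures of the sets used below, and the index sets $S_\pm$. This divides the integral into $T^{O(1)}$ pieces.

Suppose first that $V\ge kT_1/20$. Apply Lemma \ref{lemma:cost} with $S=\emptyset$ to the larger of $O^\pm$. By (i) and (ii) of Lemma \ref{lemma:structure}, the piece is at most
\[\exp\big(-mk(1-2\eta)T-(m-1-\ve)V/2+o(T)\big).\]
Since $m\ge2$, this is bounded by \eqref{eq:claim}.

Suppose now that $V<kT_1/20$. By (iii), there are disjoint sets $S_\pm$ with $S_\pm\times[-T_1,T_1]\subset O^\pm$ and $\#S_++\#S_-\ge k/2$. The sets $O^-\cap(S_+\times[0,T_1])$ and $O^+\cap(S_-\times[-T_1,0])$ are disjoint subsets of $O^-\cap O^+$. So (i) gives
\[\big|O^-\setminus(S_+\times[0,T_1])\big|+\big|O^+\setminus(S_-\times[-T_1,0])\big|\ge2k(1-2\eta)T-O(1).\]
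Take the geometric mean of the two bounds in Lemma \ref{lemma:cost}, and use (ii). The piece is at most
\[\exp\big(-mk(1-2\eta)T-(m-1)kT_1/4+kT_1/30+o(T)\big),\]
which is again bounded by \eqref{eq:claim}.

By \eqref{eq:reduce} and \eqref{eq:claim}, $\Eb|I|^k\le\lambda^{k((2m+1)\eta-(m-1)/500)+o(1)}$. For $m\ge2$, we have $2m+1\le5(m-1)$, so the coefficient of $k$ is at most $-3/2000$. This completes the proof.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Riesz products}\label{sec:riesz}
Fix a metric $g$ which satisfies Proposition \ref{prop:as}. Denote by $Q$ the generator of $a_t$. Write $\av u=\int u\,d\Vol_L$, $\Es u=\av u\,1$, and $\Lc_tu=u\circ a_{-t}$. A function inside a product of operators acts by multiplication.

\subsection{Two facts about the geodesic flow}
We use the following known results, which hold on every closed negatively curved manifold.

The first is due to Faure--Sj\"ostrand \cite{FS} and Nonnenmacher--Zworski \cite[Theorem 4]{NZ}; see also Tsujii \cite{Ts}. There is an anisotropic Sobolev space $C^\infty(S\M)\subset\Hc\subset\mathcal D'(S\M)$ on which smooth functions act boundedly and $\Lc_t$ is a strongly continuous semigroup. For some $\vartheta>0$, the resolvent $(z+Q)^{-1}$ on $\Hc$ has a single pole in $\operatorname{Re}z\ge-\vartheta$ and grows at most polynomially there. The pole is at $0$, is simple, and has residue $\Es$. Put $\|u\|_j=\sum_{i\le j}\|Q^iu\|_\Hc$. Shifting the contour in the inverse Laplace transform gives an integer $N$ such that
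\begin{equation}\label{eq:mixing}
\|(\Lc_t-\Es)u\|_j\le C_je^{-\vartheta t}\|u\|_{j+N}\quad\text{for }t\ge0.
\end{equation}
By the closed graph theorem, after increasing $r$, we have $\|bu\|_j\le C\|b\|_{C^r}\|u\|_j$ for $j\le2N$.

Put $\Gc=\int_0^\infty(\Lc_t-\Es)\,dt$. For smooth functions with mean zero, define
\[\Vc(u,\psi)=\int_\R\av{\psi\,\Lc_tu}\,dt=\av{\psi\,\Gc u}+\av{u\,\Gc\psi}.\]
The second fact is due to Guillarmou \cite[Theorems 1.1 and 3.1]{G}; see also \cite{GL} and \cite[Section 2.2]{GKL}. For real $u$, we have $\Vc(u,u)\ge0$, with equality only if $u=Qv$ for a smooth $v$. Moreover, define the normal operator on $\M$ by $\Nc1=0$ and
\[\int_\M(\Nc f)f'\,d\Vol_\M=\Vc(f\circ\Pi,f'\circ\Pi)\quad\text{for $f,f'$ with mean zero}.\]
Then $\Nc$ is a self-adjoint elliptic pseudodifferential operator of order $-1$ whose kernel consists of the constants. Denote by $\Nc^{-1}$ its inverse on the distributions with mean zero, extended by $0$ on the constants. It is a pseudodifferential operator of order $1$.

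In particular, the function $\vp$ in Theorem \ref{thm:prescribed} satisfies $\Vc(\vp,\vp)>0$. Since $\Vc$ is unchanged by the velocity reversal, $\Vc(\vp,f\circ\Pi)=0$.

\subsection{The measure}
We choose the constants in the following order. Let $r'=r+2n$, $C_2=r+r'+n+1$, and $\alpha=c_*/8$. Choose $0<\theta<1$ with
\begin{equation}\label{eq:theta}
\left(8C_0e^{C_2}\right)^{3\theta}\le e^{c_*/4}.
\end{equation}
Choose $A\ge C_2$ with $A\theta\ge n+r+1$, and $P\ge1$ with $\vartheta P\ge C_2+4A$. Finally, let $j_0$ be a large integer. The constants $C$ below do not depend on $j_0$. Put
\[p_j=(1-e^{-\alpha})e^{-\alpha(j-j_0)}\quad\text{for }j\ge j_0,\]
so that $\sum p_j=1$. Suppose that $b_j$, $j\ge j_0$, are smooth real functions on $S\M$ with
\begin{equation}\label{eq:marks}
\av{b_j}=0,\qquad|b_j|\le\tfrac12,\qquad\|b_j\|_{C^r}\le e^{C_2j}.
\end{equation}
We divide time into blocks. A block has type $j$ with probability $p_j$. It then consists of a gap of length about $Pj$, a factor $1+b_j$, and a second such gap. The corresponding operators are
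\[\Kc_j=\int\chi(t-Pj)\Lc_t\,dt,\qquad\Tc_j=\Kc_j(1+b_j)\Kc_j,\qquad\Tc=\sum_jp_j\Tc_j.\]
Averaging against $\chi$ is smoothing along the flow. So \eqref{eq:mixing} gives $\|(\Kc_j-\Es)u\|_{2N}\le Ce^{-\vartheta Pj}\|u\|_0$. Since $\Es(1+b_j)\Es=\Es$, the operators $\Rc_j=\Tc_j-\Es$ satisfy
\begin{equation}\label{eq:Rj}
\|\Rc_ju\|_{2N}\le e^{-3Aj}\|u\|_0.
\end{equation}
Thus $\Tc=\Es+\Rc$, with $\Rc=\sum p_j\Rc_j$, is a small perturbation of a projection of rank one. It has a simple real eigenvalue $\kappa$ close to $1$, and the rest of its spectrum is close to $0$. The right and left eigenvectors are
\begin{equation}\label{eq:eigen}
h=\sum_{q\ge0}\kappa^{-q}\Rc^q1\quad\text{and}\quad\ell(u)=\sum_{q\ge0}\kappa^{-q}\av{\Rc^qu},\quad\text{with }\av h=\ell(1)=\kappa.
\end{equation}
Moreover, $\kappa^{-q}\Tc^q$ converges in norm to $u\mapsto\ell(u)h/\ell(h)$.

To evaluate $\psi\in C^\infty(S\M)$ at a time inside a block, define
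\begin{gather*}
\Oc_j(\psi)=\int_0^\infty\!\!\int_0^\infty\chi(t+t'-Pj)\,\Lc_{t'}\psi\Lc_t\,dt\,dt',\\
\Sc_j(\psi)=\Kc_j(1+b_j)\Oc_j(\psi)+\Oc_j(\psi)(1+b_j)\Kc_j,\qquad\nu(\psi)=\sum_jp_j\,\ell\big(\Sc_j(\psi)h\big).
\end{gather*}

\begin{lemma}[Ergodicity]\label{lemma:ergodic}
The number $Z=\nu(1)$ satisfies $0<Z\le Cj_0$, and $\nu/Z$ is an ergodic invariant probability measure.
\end{lemma}

\begin{proof}
Consider a random sequence $(z_i,j_i,t_i,t_i')$, $|i|\le q$. The triples $(j_i,t_i,t_i')$ are independent with law $p_j\chi(t-Pj)\chi(t'-Pj)\,dt\,dt'$. The vector $z_{-q}$ is independent of them with law $d\Vol_L$, and $z_{i+1}=a_{t_i+t_i'}z_i$. Multiply this law by the positive function $\prod_i(1+b_{j_i}(a_{t_i}z_i))$ and normalize it.

Let $G(z,j,t,t')$ be smooth, and either equal to $1$ or zero for all but finitely many $j$. Put
\[\Tc[G]=\sum_jp_j\iint\chi(t-Pj)\chi(t'-Pj)\,\Lc_{t'}(1+b_j)\Lc_t\,G(\cdot,j,t,t')\,dt\,dt'.\]
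As $q\to\infty$, the expectation of a product of such functions $G_1,\dots,G_d$, evaluated at $d$ fixed consecutive terms, converges to
\[\kappa^{-d}\,\ell\big(\Tc[G_d]\cdots\Tc[G_1]h\big)/\ell(h).\]
The probability that $j_i=j$ is $O(p_j)$, so the laws are tight. They therefore converge to a stationary law on two-sided sequences. Inserting a high power of $\Tc=\Tc[1]$ in the formula shows that this law is mixing.

Its suspension flow under the roof function $t_0+t_0'$ is therefore ergodic. The roof function has mean at most $Cj_0$. The map which sends a sequence and a height $t$ to $a_tz_0$ intertwines the suspension flow with $a_t$. Taking $G=\int_0^{t+t'}\psi\circ a_u\,du$, one type $j$ at a time, shows that the image of the suspension measure is $\nu/(\kappa\ell(h))$. This proves the lemma.
\end{proof}

\subsection{The nonlinear error}
Define a distribution $\Ec$ on $S\M$ by $\Ec(1)=0$ and
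\begin{equation}\label{eq:linear}
\nu(\psi)=\kappa^2\sum_jp_j\Vc(b_j,\psi)+\Ec(\psi)\quad\text{for }\av\psi=0.
\end{equation}

\begin{lemma}[Bounds on the error]\label{lemma:error}
The following hold uniformly under \eqref{eq:marks}.
\begin{enumerate}[(i)]
\item $|\Ec(\psi)|\le Ce^{-Aj_0}\|\psi\|_{C^r}$.
\item Let $K'$ be a function on $\M$ with mean zero. Suppose that $K'=K+O_{C^\infty}(\lambda^{-\infty})$, where $K$ is as in Proposition \ref{prop:as} and $\|\beta\|_{C^r}\le C$. Then $|\Ec(K'\circ\Pi)|\le C\lambda^{-c_*/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $\av\psi=0$. In $\Oc_j(\psi)$, write each $\Lc_t$ as $\Es+(\Lc_t-\Es)$. Since $\Es\psi\Es=0$, \eqref{eq:mixing} gives
\[\big\|\big(\Oc_j(\psi)-\Es\psi\Gc-\Gc\psi\Es\big)u\big\|_0\le Cje^{-\vartheta Pj}\|\psi\|_{C^r}\|u\|_{2N}.\]
Replace also $\Kc_j$ by $\Es$ in $\Sc_j(\psi)$. Using $\Es\Gc=\Gc\Es=0$ and $\av h=\ell(1)=\kappa$, we obtain
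\begin{equation}\label{eq:block}
\ell\big(\Sc_j(\psi)h\big)=\kappa^2\Vc(b_j,\psi)+\kappa\av{\psi\,\Gc h}+\kappa\,\ell(\Gc\psi)+O\big(e^{-3Aj}\|\psi\|_{C^r}\big).
\end{equation}
By \eqref{eq:Rj} and \eqref{eq:eigen}, $h$ and $\ell$ differ from $1$ and $\av\cdot$ by $O(e^{-3Aj_0})$. So the two middle terms are $O(e^{-3Aj_0}\|\psi\|_{C^r})$. This proves (i).

For (ii), let $\psi=K'\circ\Pi$, so that $\|\psi\|_{C^r}\le C\lambda^{n+r}$. We make three truncations in
\[\Ec(\psi)=\sum_jp_j\Big(\ell\big(\Sc_j(\psi)h\big)-\kappa^2\Vc(b_j,\psi)\Big).\]
First, for $j>\theta T$, replace the summand by the two middle terms of \eqref{eq:block}. Second, expand \eqref{eq:eigen} into words $\Rc_{j_1}\cdots\Rc_{j_q}$, and keep only those with $j_1+\dots+j_q\le\theta T$. By \eqref{eq:Rj}, this changes $h$ and $\ell$ by $O(e^{-2A\theta T})$. Third, cut off the time integrals in $\Gc$ and $\Vc$ at $P\theta T$. The remaining $b_j$ satisfy $\|b_j\|_{C^r}\le e^{A\theta T}$. So the total error is
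\[O\big(e^{-A\theta T}\|\psi\|_{C^r}\big)=O(\lambda^{-1}).\]

In what remains, expand each $\Rc_j=\Tc_j-\Es$ and each $\Lc_t-\Es$. A factor $\Es$ splits a term into a product of integrals. Those integrals which do not contain $\psi$ are bounded by $3/2$ per factor $1+b_j$. We obtain a superposition of integrals $\av{F\psi}$, whose coefficients have total mass at most
\[CT\Big(\sum_{q\le\theta T}4^q\Big)^2\le CT\,16^{\theta T}.\]
Each $F$ is a product of factors $(1+b_j)\circ a_t$ or $b_j\circ a_t$. The sum of their types is at most $3\theta T$, and $|t|\le BT$ for an integer $B$ which depends only on $P$. By Proposition \ref{prop:as} and \eqref{eq:theta}, the superposition is at most
\[CT\,16^{\theta T}\left(2C_0e^{C_2}\right)^{3\theta T}\lambda^{-c_*}\le C\lambda^{-c_*/2}.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:prescribed}}
It remains to choose the $b_j$ such that the linear term in \eqref{eq:linear} cancels the projection of $\Ec$. Take a smooth partition of unity $1=\sum_{j\ge0}q_j$ on $[0,\infty)$, with $q_j(\xi)=q(e^{-j}\xi)$ for $j\ge1$ and $q$ supported in $[1/e,e]$. Let $\Delta_g$ be the non-negative Laplacian. For a distribution $f$ on $\M$, write $f_j=q_j(\sqrt{\Delta_g})f$. For a function $f$, write
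\[\Xs f(z)=\int\chi(t)f(\Pi a_tz)\,dt.\]

\textit{Step 1: The correction is small along every geodesic.} Let $f^\Ec=\Nc^{-1}\Pi_*\Ec$. We claim that
\begin{equation}\label{eq:correction}
\|f^\Ec\|_{H^{-r'}}\le Ce^{-Aj_0}\quad\text{and}\quad\|\Xs f^\Ec_j\|_\infty\le Ce^{-c_*\max(j,j_0)/2}\quad\text{for }j\ge0.
\end{equation}
The first bound follows from (i) of Lemma \ref{lemma:error} and the Sobolev embedding. For the second, let $\delta_z$ be the measure $f\mapsto\Xs f(z)$ on $\M$. Then
\[\Xs f^\Ec_j(z)=\Ec(K'\circ\Pi),\quad\text{where }K'=\Nc^{-1}q_j(\sqrt{\Delta_g})\delta_z.\]
The function $K'$ has mean zero. Choose the frame in \eqref{eq:K} such that $\gamma$ is the geodesic through $z$, with its midpoint at $\Pi z$. Since $g$ is close to $g_0$, the support of $\delta_z$ lies in $|x|\le\delta/4$. In the coordinates $(x_1,\ys)$, the measure $\delta_z$ is a smooth function $\tilde\chi(x_1)$ times the Dirac mass at $\ys=0$.

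Put $\lambda=e^j$. The operator $\lambda^{-1}\Nc^{-1}q_j(\sqrt{\Delta_g})$ is a semiclassical pseudodifferential operator with parameter $1/\lambda$, whose symbol $\mathsf a$ is supported in $1/e\le|\xi|_g\le e$; see \cite[Chapter 14]{Zw}. So, up to $O_{C^\infty}(\lambda^{-\infty})$, the function $K'$ has the form \eqref{eq:K} with
\[\beta(x,\zeta)=\frac{\lambda}{(2\pi)^n}\iint e^{i\lambda(x_1-u)\xi_1}\mathsf a(x,\xi_1,\zeta)\tilde\chi(u)\,du\,d\xi_1.\]
This amplitude is bounded in $C^\infty$, uniformly in $z$. By pseudolocality and the rapid decay of the Fourier transform of $\tilde\chi$, we may cut it off to $|x|\le\delta/3$ and $1/5\le|\zeta|\le5$. For $j>j_0$, apply (ii) of Lemma \ref{lemma:error} with $T=j$. For $j\le j_0$, apply (i) with $\|K'\|_{C^r}\le Ce^{(n+r)j_0}$. This proves \eqref{eq:correction}.

\textit{Step 2: A compact set of parameters.} Let $\mathcal C$ be the set of pairs $(f,\tau)$, where $f$ is a real distribution on $\M$ with mean zero and $\tau\in\R$, such that
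\[\|f\|_{H^{-r'}}\le1,\qquad|\tau|\le e^{-2\alpha j_0},\qquad\|\Xs f_j\|_\infty\le e^{-2\alpha\max(j,j_0)}\text{ for }j\ge0.\]
It is convex and weakly compact in $H^{-r'}\times\R$. For $(f,\tau)\in\mathcal C$, define
\[b_{j_0}=p_{j_0}^{-1}\Big(\tau\vp+\sum_{j\le j_0}\Xs f_j\Big)\quad\text{and}\quad b_j=p_j^{-1}\Xs f_j\quad\text{for }j>j_0.\]
We have $p_j^{-1}\le Ce^{\alpha j}$ and $\|f_j\|_{C^r}\le Ce^{(r+r'+n)j}$. So \eqref{eq:marks} holds for large $j_0$. The form $\Vc$ is unchanged when one argument is moved along the flow. Hence \eqref{eq:linear} gives, for smooth $f'$ with mean zero,
\begin{equation}\label{eq:moments}
\nu(f'\circ\Pi)=\kappa^2\int_\M(\Nc f)f'\,d\Vol_\M+\Ec(f'\circ\Pi),\qquad\nu(\vp)=\kappa^2\tau\Vc(\vp,\vp)+\Ec(\vp).
\end{equation}

\textit{Step 3: The fixed point.} With $\kappa$, $Z$, and $\Ec$ determined by $(f,\tau)$, let
\[\Psi(f,\tau)=\left(\frac{Z\Nc^{-1}(\omega-1)-f^\Ec}{\kappa^2},\ \frac{Zs-\Ec(\vp)}{\kappa^2\Vc(\vp,\vp)}\right).\]
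Recall that $2\alpha=c_*/4$. By \eqref{eq:correction} and (i) of Lemma \ref{lemma:error}, we can fix $j_0$ so large that the terms involving $\Ec$ always lie in $\frac12\mathcal C$. Next, $Z\le Cj_0$ and
\[\big\|(\Nc^{-1}(\omega-1))_j\big\|_\infty\le Ce^{-j}\|\omega-1\|_{C^2}.\]
So the other terms lie in $\frac12\mathcal C$ if $\ve_0$ is small. Thus $\Psi$ maps $\mathcal C$ into itself.

The map $\Psi$ is continuous for the weak topology, which is metrizable on $\mathcal C$. Indeed, weak convergence of $(f,\tau)$ implies convergence of each $b_j$ in $C^\infty$. By the uniform bound \eqref{eq:Rj}, the operator $\Rc$ converges in norm, and so do $\kappa$, $h$, and $\ell$. The series defining $Z$ and $\Ec(\psi)$ converge uniformly on $\mathcal C$, by the proof of Lemma \ref{lemma:ergodic} and by \eqref{eq:block}. So these quantities converge as well.

By the Schauder--Tychonoff theorem, $\Psi$ has a fixed point. At this point, \eqref{eq:moments} reads
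\[\nu(f'\circ\Pi)=Z\int_\M\omega f'\,d\Vol_\M\quad\text{and}\quad\nu(\vp)=Zs.\]
The first identity also holds for constant $f'$. By Lemma \ref{lemma:ergodic}, $\mu=\nu/Z$ is an ergodic invariant probability measure with $\Pi_*\mu=\omega\,d\Vol_\M$ and $\int\vp\,d\mu=s$. This proves Theorem \ref{thm:prescribed}, and with it Theorem \ref{thm:main}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
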